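# A Constant-Factor Approximation Algorithm for Multi-Period $k$-Median and Applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the *multi-period $k$-median* problem, in which $k$ facilities serve a demand that changes over time and may be moved between periods. The objective is the distance travelled by the facilities plus the connection cost of all periods. We give a deterministic polynomial-time $O(1)$-approximation algorithm for general metrics. It uses exactly $k$ facilities, and its ratio depends neither on the number of periods nor on the price of movement. The previous guarantee was $O(\log n)$. As consequences, we obtain (a) the first $O(1)$-approximation for *stochastic $k$-server* in general metrics, and (b) an absolute constant ratio for *dynamic ordered $k$-median* with any fixed number of periods, which answers a question of Deng, Li and Rabani. The algorithm carries Swamy's two-stage rounding for matroid median over to a time-expanded network. The main new ingredient is an inequality for points moving in an arbitrary metric space.

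## 1 Introduction

We study a facility location problem in which the facilities can follow the demand, at a price. An instance of *multi-period $k$-median* consists of a metric space $(V,d)$ on $n$ points, an integer $k\ge1$, and periods $t=0,\dots,T$ with $T\geq 1$. Period $t$ has a nonempty set $F_t\subseteq V$ of permitted locations and a demand $w_t(j)\ge0$ at each $j\in V$. We must choose for each $t$ a multiset $S_t$ of $k$ points of $F_t$, so as to minimize
$$\sum_{t=1}^T W(S_{t-1},S_t)+\sum_{t=0}^T\sum_{j\in V}w_t(j)\,d(j,S_t).$$
Here $W$ is the cost of a cheapest perfect matching between two multisets. The start $S_0$ may be free or prescribed, and we treat both versions. A price per unit of movement is modelled by scaling the demands.

The problem contains $k$-median, and with a prescribed start and $T=1$ it is mobile facility location [11]. On the line it is known as facility reallocation [12] and can be solved exactly [10]. Dehghani et al. [8] reduced stochastic $k$-server to it, and obtained an $O(\log n)$-approximation for general metrics through tree embeddings. Deng, Li and Rabani [9] studied it with ordered connection costs. They gave a constant ratio for two periods. For three or more periods, their ratio grows with the price of movement divided by the smallest weight. They asked whether this dependence can be removed, and noted the connection with stochastic $k$-server.

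We obtain the following results.

- We give a deterministic polynomial-time $O(1)$-approximation for multi-period $k$-median, and thereby show that its natural LP relaxation has constant integrality gap (Section 3).
- Our rounding does not look at the demands, and it bounds the whole distribution of each connection distance. It therefore also handles powers of distances, ordered objectives, and opening costs (Section 4).
- We derive $O(1)$-approximations for stochastic $k$-server, and for offline facility reallocation and $k$-page migration, in general metrics (Section 5).

The constants in the proof are enormous, of the order of $10^{31}$. We have not tried to reduce them.

Our plan is the one that Swamy [13] used for matroid median, and that goes back to work on data placement [1]. A clustering step in the manner of Charikar et al. [5], followed by an integrality theorem, produces a half-integral solution. In a half-integral solution, a ball with mass more than $\frac12$ has a full unit. A second clustering step and a second use of integrality therefore produce an integer solution without extra facilities.

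With many periods, the integrality theorem at our disposal is the one for network flows. It controls the mass at single points, but not the mass of a cluster. We must therefore move each cluster to one point, and do so again whenever the clustering changes. Since the demands may be tiny, this has to be charged to the movement of the LP solution alone. The difficulty is that one moving piece of mass can disturb clusters at many distance scales at once, so that charging each scale separately loses a logarithmic factor. Lemma 3.1 removes this loss.

Keeping a cluster until it has lost a fixed amount of mass is a familiar device in dynamic rounding. Buchbinder, Levin and Yang [3] use it for clustering with extra centers and unit cost per change. Tail bounds on connection distances appear, for one period, in Charikar and Li [6]. The online version of clustering with movement costs was recently studied by Coester, Huang and Mitzenmacher [7]. Our rounding is offline.

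## 2 An LP relaxation for multi-period $k$-median

Write $B(p,R)=\{q\in V:d(p,q)\le R\}$, $v(A)=\sum_{i\in A}v(i)$, and $a^+=\max\{a,0\}$. Running times are polynomial in $n$, $k$, $T$ and the size of the numbers.

A *schedule* is a sequence $y=(y_0,\dots,y_T)$ in which $y_t\in\mathbb R_+^V$ is supported on $F_t$ and has total mass $k$. If the start is prescribed, $y_0$ must equal it. The *length* of $y$ is $\operatorname{len}(y)=\sum_{t\geq 1} W(y_{t-1},y_t)$, where $W$ now denotes the optimal transportation cost. Integral schedules are exactly the feasible solutions. The relaxation, which is essentially that of [8, 9], is
$$\begin{aligned}\min\quad&\operatorname{len}(y)+\sum_{t,j}w_t(j)\sum_i d(i,j)\,\xi_{tij}\\ \text{s.t.}\quad&\textstyle\sum_i\xi_{tij}=1\quad\forall t,j,\qquad 0\le\xi_{tij}\le y_t(i)\quad\forall t,i,j,\qquad y\text{ a schedule}.\end{aligned}\tag{P}$$

Consider the network with one arc for each pair $(i,t)$, $i\in F_t$, and with an arc of cost $d(i,i')$ from the head of $(i,t-1)$ to the tail of $(i',t)$. A schedule lists the values on the arcs $(i,t)$ of a flow of value $k$ from layer $0$ to layer $T$. Its length is the least cost of such a flow. Hence (P) is a linear program of polynomial size.

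Call $y$ *$\frac1N$-integral* if $Ny$ is integral. Scale a cheapest flow for a schedule by $N$, and decompose it into integral flows that lie between its floor and its ceiling. This gives the following standard fact.

**Lemma 2.1.** *Given a rational schedule $y$ and an integer $N\geq 1$, we can compute a distribution of polynomial support over $\frac1N$-integral schedules $\hat y$ such that $\mathbb E\,\hat y=y$, $\mathbb E\operatorname{len}(\hat y)\le\operatorname{len}(y)$, and always $\lfloor Ny_t(i)\rfloor\le N\hat y_t(i)\le\lceil Ny_t(i)\rceil$.*

## 3 A constant-factor approximation via LP-rounding

Let $y$ be any rational schedule. We round it to a random integral schedule $S$ such that, for absolute constants $\alpha$ and $\beta\ge48$,
$$\mathbb E\operatorname{len}(S)\le\beta\operatorname{len}(y),\tag{1}$$
$$\Pr[d(p,S_t)>\alpha R]\le48\,\bigl(1-y_t(B(p,R))\bigr)^+\qquad\text{for all }t,\ p\in V,\ R\ge0.\tag{2}$$

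### 3.1 Overview of the algorithm

Only balls with mass close to $1$ matter in (2). If each such ball had its mass at a single point, Lemma 2.1 with $N=1$ would suffice. We approach this situation in two stages.

First we gather most of the mass of each such ball at a nearby *center*. We then fill each center, up to one unit, with the mass that lies well inside the distance to the next heavy point. Now we round to a half-integral schedule. A center always keeps half a unit. It lacks the other half with probability proportional to its deficit, and in that case the next heavy point supplies it.

In the second stage we gather again. By half-integrality, the gathered points now carry full units, and Lemma 2.1 finishes the job.

Section 3.2 proves the inequality that pays for all of these movements, and Section 3.3 describes the gathering procedure. The two stages follow in Sections 3.4 and 3.5.

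### 3.2 An inequality for moving points

A *particle* is a sequence of points $a(0),a(1),\dots$ of $V$. Its *travel* is $\sum_t d(a(t-1),a(t))$. Distinct particles may occupy the same point.

Fix a finite set of particles. A *departure* of particle $z$ with *radius* $r>0$ is a time interval $[s,t]$ such that

- at time $s$, some other particle is within distance $r/80$ of $z$, and
- at time $t$, every other particle is at distance at least $r$ from $z$.

A family of departures is *disjoint* if any two departures of the same particle share at most an endpoint.

**Lemma 3.1.** *If the particles have total travel $\Lambda$, then the radii in a disjoint family of departures sum to at most $500\Lambda$.*

**Proof.** Write $z_e$, $[s_e,t_e]$ and $r_e$ for the particle, interval and radius of departure $e$. Round each $r_e$ down to a power of $2$. At time $s_e$, some other particle is then within $r_e/40$ of $z_e$.

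The departures for which $z_e$ travels at least $r_e/4$ during $[s_e,t_e]$ have total radius at most $4\Lambda$. Split the others into four classes according to $\log_2r_e \bmod 4$. Within a class, two radii are equal or differ by a factor of at least $16$. We show that the total radius $R$ of a class is at most $60\Lambda$. The lemma follows, since $2(4+4\cdot60)\le500$.

*The process.* We sweep through time and maintain a set of *live* departures. Each live $e$ points at a particle $\pi(e)\ne z_e$, and $\ell_e$ denotes the current distance between $z_e$ and $\pi(e)$. The live departures are partitioned into *chains*. A chain $e_1,\dots,e_m$ has strictly increasing radii and satisfies $\pi(e_{i+1})=z_{e_i}$. The *quota* of $e$ is $r_e/8$ if $e$ is last in its chain, and $r_e/4$ otherwise. There are two operations.

- *Retire.* If $\ell_e$ is at least the quota of $e$, then retire $e$ and discard the departures before it in its chain. All of these cease to be live.
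- *Merge.* Suppose that nothing can be retired, and that the first members of two chains point at the same particle $b$. Of the two last members, let $e$ be one with the smaller radius. Let $f$ be the first member of the other chain with $r_f>r_e$. Discard the departures before $e$ and before $f$ in their chains, and set $\pi(f)=z_e$. This leaves one chain $e,f,\dots$.

At each time, after the particles have moved, we first retire as long as possible. Next, each departure $e$ starting at this time becomes a chain by itself, pointing at another particle within distance $r_e/40$. Then we apply the two operations as long as possible. This terminates, because retiring removes a departure and merging removes a chain.

At time $t_e$, a live $e$ has $\ell_e\ge r_e$, so it is removed before new departures are added. Thus distinct live departures belong to distinct particles. In particular, a merge preserves $\pi(f)\ne z_f$.

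We claim that in a merge, the other chain has no member $e'$ of radius $r=r_e$. Otherwise, following both chains down to $b$ and using the quotas gives
$$d(z_e,z_{e'})\le\Bigl(\frac r8+\frac r4\cdot\frac1{15}\Bigr)+\frac r4\cdot\frac{16}{15}<\frac r2.$$
Each of the two particles travels less than $r/4$ from now until time $\min\{t_e,t_{e'}\}$. At that time they are at distance less than $r$, contradicting the definition of a departure. So $f$ exists, and every departure discarded in the merge has radius at most $r_e/16$.

*The accounting.* A departure acts as $e$ in at most one merge, because it is never last in its chain afterwards. Call it *used* once it has done so. The departures discarded in that merge have total radius at most $2r_e/15$. Those discarded when $e$ retires have total radius at most $r_e/15$. Hence the discarded departures have total radius $R_{\rm dis}\le R/5$, and the retired ones have total radius $R_{\rm ret}\ge4R/5$.

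Let $\Phi$ be the sum of $\ell_e$ over the live departures. It is $0$ at the beginning and at the end, and it changes as follows.

1. Movement raises $\Phi$ by at most $3\Lambda$ in total. Indeed, when the particles move, each has at most one live departure of its own and is pointed at by at most two. These are the first member of one chain and the successor of its own departure.
2. New departures raise $\Phi$ by at most $R/40$ in total.
3. A merge raises $\ell_f$ by at most $d(\pi(f),b)+d(b,z_e)$, where $\pi(f)$ is the old pointer. This is at most $\ell_e$ plus the sum of the discarded $\ell$-values. So $\Phi$ rises by at most $\ell_e\le r_e/8$.
4. Retiring $e$ lowers $\Phi$ by at least $r_e/8$, and by at least $r_e/4$ if $e$ is used.

A retired departure thus repays its own merge, if any, and has $r_e/8$ left over. We conclude that
$$R_{\rm ret}/8\le3\Lambda+R/40+R_{\rm dis}/8,$$
which gives $R\le60\Lambda$. ∎

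We need a version for fractional mass. Give every particle mass $1/N$, and let $0<\eta\le1$. An *$\eta$-departure* of $z$ with radius $r>0$ is an interval $[s,t]$ such that, for some $m\le1$,

- at time $s$, the mass within distance $r/80$ of $z$ is at least $m+\eta$, and
- at time $t$, the mass at distance less than $r$ from $z$ is at most $m$.

An *$\eta$-arrival* is an $\eta$-departure in reversed time.

**Corollary 3.2.** *If the total travel is $NL$, then the radii in a disjoint family of $\eta$-departures, or of $\eta$-arrivals, sum to at most $4000NL/\eta$.*

**Proof.** Sample each particle independently with probability $p=1/(2N)$. Consider an $\eta$-departure of $z$. Let $A$ be the set of particles at distance less than $r$ from $z$ at time $t$. Let $A'$ be the set of particles outside $A$ that are within $r/80$ of $z$ at time $s$. Then $z\in A$, $|A|\le N$ and $|A'|\ge\eta N$.

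With probability at least $p\cdot\frac12\cdot(1-e^{-\eta/2})\ge p\eta/8$, the sample contains $z$, no other member of $A$, and some member of $A'$. In that case $[s,t]$ is a departure in the sample. The expected travel of the sample is $pNL$, so Lemma 3.1 gives $(p\eta/8)\sum r\le500\,pNL$. For arrivals, reverse time. ∎

### 3.3 Consolidating a schedule

A $\frac1N$-integral schedule $y$ has a cheapest flow that splits into $kN$ paths of value $1/N$, of which only polynomially many are distinct. We regard these as particles of mass $1/N$. Their total travel is $N\operatorname{len}(y)$.

To amortize one-time costs we use the *$M$-fold repetition* of $y$. This is the sequence $y_0,\dots,y_T,y_{T-1},\dots,y_0,y_1,\dots$ with $M$ *passes* of $T$ steps each, along which the particles retrace their paths. Throughout, $\lambda=2000$.

**Lemma 3.3.** *Let $0<\eta\le\frac16$. Given a $\frac1N$-integral schedule $y$, we can compute a $\frac1N$-integral schedule $x$ with $\operatorname{len}(x)=O(\eta^{-2})\operatorname{len}(y)$ such that the following hold for all $t$, $p$ and $R\ge0$.*

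*(a) If $B(p,R)$ has mass at least $1-\eta$ under $y_t$ or under $x_t$, then $x_t(c)>1-3\eta$ for some $c\in B(p,\lambda R)$.*

*(b) If $y_t(B(p,R))\ge1-\eta$, then $x_t(B(p,\lambda R))\ge y_t(B(p,R))$.*

**Proof.** We work on the $4k$-fold repetition of $y$, which has length $L=4k\operatorname{len}(y)$. Let $\rho_t(p)$ and $\rho'_t(p)$ be the least radii at which the ball around $p$ has mass at least $1-\eta$ and at least $1-2\eta$, respectively, at time $t$. Both are $1$-Lipschitz in $p$. For a particle $a$, write $\rho_t(a)$ for $\rho_t(a(t))$.

We maintain disjoint *groups* of particles, each with a radius fixed at its birth. At each time $t$ we do the following.

1. From each group of radius $r$, *release* every member $a$ that has travelled more than $r$ since the birth of the group, or that has $\rho_t(a)<r/160$.
2. *Dissolve* every group whose remaining mass is at most $1-3\eta$.
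3. While some $p\in V$ has no group member in $B(p,2\rho_t(p))$, choose $c\in V$ minimizing $2\rho'_t(c)+d(c,p)$. Create a group of radius $r=\rho'_t(c)$ from $\lceil(1-2\eta)N\rceil$ particles in $B(c,r)$.

In step 3, comparing $c$ with $p$ shows that $B(c,r)\subseteq B(p,2\rho_t(p))$, so these particles are available. Comparing $c$ with any $q\in B(c,r)$ gives
$$\rho'_t(q)\ge r/2.\tag{3}$$
Hence, after the three steps, the members of a group of radius $r$ are within $4r$ of one another, and each member $a$ satisfies $r\le160\rho_t(a)$.

Among the particles that stay in a group throughout its life, let the *leader* be one that travels least during that life. Define a modified sequence by placing every group member at the position of its leader, and every other particle at its own position. We output the shortest pass of this sequence, reversed if necessary. Copies of a path within a group behave identically, so the procedure runs in time polynomial in $\log N$ and the input size.

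*Properties (a) and (b).* A particle $a$ is displaced by at most $640\rho_t(a)$. Suppose that $y_t(B(p,R))\ge1-\eta$. Every particle in this ball has $\rho_t(a)\le2R$, which gives (b). By step 3, some group member $a$ lies within $2R$ of $p$. It has $\rho_t(a)\le3R$, so its leader is within $1922R$ of $p$. This gives (a).

Suppose instead that $x_t(B(p,R))\ge1-\eta$. If the ball contains a leader, then (a) holds. If not, all of this mass is undisplaced, and we are in the previous case.

The support of $x_t$ lies in that of $y_t$. Also, (b) with $R=0$ shows that an integral $y_0$ is unchanged. So $x$ is a schedule.

*Length.* Let $Z$ be $1/N$ times the sum, over all releases, of the radius of the group concerned. Releases caused by travel contribute at most $L$. For any other release, (3) shows that the interval from the birth of the group to the release is an $\eta$-arrival of radius $r/2$, with $m=1-2\eta$. These arrivals form a disjoint family. By Corollary 3.2,
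$$Z\le L+8000L/\eta.$$
A dissolved group has released mass at least $\eta$, so the radii of the dissolved groups sum to at most $Z/\eta$.

Consider one step of one particle in the modified sequence. If the particle is in the same group at both ends of the step, it moves with the leader. A group has mass at most $1$, and its leader was chosen from a set of mass more than $\frac12$. Such steps therefore cost at most $2L$ in total.

Otherwise the particle moves by at most its own step, plus $4r$ if it leaves a group of radius $r$, plus $2r'$ if it joins a group of radius $r'$. So the modified sequence has length at most
$$3L+6Z/\eta+4Z=O(L/\eta^2),$$
apart from the cost of joining groups that are never dissolved. There are fewer than $2k$ such groups, and each is joined in a single step. At least $2k$ passes contain none of these steps, and one of those passes has length $O(\eta^{-2})\operatorname{len}(y)$. ∎

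### 3.4 Obtaining a half-integral schedule $\hat y$

**Step I: Creating centers and hubs.** Apply Lemma 3.3 to $y$ with $\eta=\frac1{48}$, taking $N$ to be a common denominator. Apply it to the result with $\eta=\frac1{12}$, and call the outcome $x$.

A point $c$ is a *hub* at time $t$ if $x_t(c)\ge\frac34$, and a *center* if $x_t(c)\ge\frac{15}{16}$. For a center $c$, let $\gamma_t(c)$ be the distance to the nearest other hub, or $\infty$ if there is none.

**Step II: Filling the centers and rounding.** By linear programming, find a shortest schedule $\bar x$ such that, for all $t$,
$$\bar x_t(u)\ge\tfrac12\ \text{ for each hub }u,\qquad \bar x_t(c)\ge\min\bigl\{1,\ x_t\bigl(B(c,\gamma_t(c)/48)\bigr)\bigr\}\ \text{ for each center }c.\tag{4}$$
Apply Lemma 2.1 to $\bar x$ with $N=2$ to obtain $\hat y$.

We must show that (4) has a short solution. The next lemma says that a heavy point can cheaply collect the mass around it, out to a constant fraction of the distance to the nearest other concentration. For $0<m<1$, define
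$$\sigma_t^m(c)=\min\Bigl\{d(c,p):\ p\ne c,\ \ x_t\bigl(B(p,\tfrac{d(c,p)}{2\lambda})\bigr)\ge m\Bigr\},$$
where the minimum of the empty set is $\infty$.

**Lemma 3.4.** *Let $0<m<\theta\le1$. There is a schedule $x'$ with $\operatorname{len}(x')=O\big(\frac1{\theta-m}\big)\operatorname{len}(x)$ and $x'\le 2x$ such that, whenever $x_t(c)\ge\theta$,*
$$x'_t(c)\ge\min\bigl\{2x_t(c),\ x_t\bigl(B(c,\sigma^m_t(c)/4)\bigr)\bigr\}.\tag{5}$$

**Proof.** Work with the particles of the $M$-fold repetition of $x$, and let $L=M\operatorname{len}(x)$. Call $c$ *heavy* at time $t$ if its mass is at least $\theta$, and call $B(c,\sigma_t^m(c)/4)$ its *zone*. Distinct heavy points $c,c'$ satisfy $\sigma^m_t(c)\le d(c,c')$, so the zones are disjoint.

Every particle $a$ has a *carrier* $\kappa(a)$, initially $a$ itself. A particle carries at most one particle other than itself. At each time we update the carriers as follows.

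1. Set $\kappa(a)=a$ for every particle $a$ located at a heavy point.
2. Suppose a particle $b$ at a heavy point $c$ carries no other particle, and a particle $a$ in the zone of $c$ has a carrier that is not at $c$. Then set $\kappa(a)=b$. Repeat as long as possible.

Since the zones are disjoint, rule 2 reassigns each particle at most once at a given time. Define a modified sequence by placing each particle at the position of its carrier. No point more than doubles its mass. At a heavy point $c$, either every particle carries a second one, or the whole zone has been placed at $c$. So (5) holds.

We now bound the length, weighting all distances by the mass $1/N$. Moving with the carriers costs at most $2L$. It also raises the potential $\Psi=\frac1N\sum_ad(a,\kappa(a))$ by at most $2L$ in total. A jump under rule 1 costs exactly the amount by which it lowers $\Psi$.

Consider a jump under rule 2 at time $t$. Let $z$ be the old carrier and let $q=d(z,c)>0$ be the length of the jump.

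- If $q\ge\sigma^m_t(c)$, then $d(a,c)\le q/4$. So $d(a,\kappa(a))$ drops by at least $q/2$.
- Otherwise we call the jump *short*. It raises $d(a,\kappa(a))$ by at most $q$.

Let $Q$ be the total cost of the short jumps. Since $\Psi$ starts at $0$, the modified sequence has length at most $2L+2(2L+Q)+Q=6L+3Q$.

In a short jump, the definition of $\sigma^m_t(c)$ shows that the mass within $q/(2\lambda)$ of $z$ is less than $m$. Let $s$ be the last time at which a rule set $\kappa(a)=z$. Then $z$ was at a heavy point at time $s$. Hence $[s,t]$ is a $(\theta-m)$-departure of $z$ with radius $q/(2\lambda)$. The departures with $z=a$ form a disjoint family, and so do those with $z\ne a$.

The time $s$ fails to exist only when $a$ still has its initial carrier, which happens at most once per particle. If $\Delta$ is the diameter of $V$, Corollary 3.2 gives
$$Q\le16000\lambda L/(\theta-m)+k\Delta.$$

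Finally, reverse the backward passes and average all $M$ passes. Averaging preserves (5) and $x'\le2x$, and (5) forces an integral $x_0$ to be unchanged. By convexity of $\operatorname{len}$, the average is a schedule of length at most $O\big(\frac1{\theta-m}\big)\operatorname{len}(x)+3k\Delta/M$. Let $M\to\infty$ and use compactness. ∎

One application of Lemma 3.4 does not give (4). With a high threshold it may empty the hubs, and with a low threshold its zones may be too small. An average of the two has neither defect.

**Lemma 3.5.** *System (4) has a solution of length $O(\operatorname{len}(x))$.*

**Proof.** Let $X$ and $Y$ be given by Lemma 3.4 with $(m,\theta)=(\frac{11}{12},\frac{15}{16})$ and $(m,\theta)=(\frac12,\frac34)$, respectively. Put $v=\frac13X+\frac23Y$. This schedule has length $O(\operatorname{len}(x))$. Every hub $u$ has $Y_t(u)\ge x_t(u)\ge\frac34$, and hence $v_t(u)\ge\frac12$.

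Let $c$ be a center, and write $\sigma=\sigma_t^{11/12}(c)$ and $\sigma'=\sigma_t^{1/2}(c)$. If $\sigma$ is finite, let $p$ attain it. By Lemma 3.3(a), for the second application in Step I, there is a hub within $\sigma/2$ of $p$. That hub is not $c$. So in all cases $\gamma_t(c)\le\frac32\sigma$.

Suppose that $\sigma'\ge\sigma/8$. Then both zones of $c$ contain $B(c,\sigma/32)$, and therefore $B(c,\gamma_t(c)/48)$. Since $2x_t(c)\ge1$, both $X$ and $Y$ satisfy the constraint for $c$, and so does $v$.

Suppose that $\sigma'<\sigma/8$. The ball witnessing $\sigma'$ has mass at least $\frac12$, avoids $c$, and lies in $B(c,\sigma/4)$. Hence $X_t(c)\ge x_t(c)+\frac12$. Since $Y_t(c)\ge x_t(c)$, we get $v_t(c)\ge\frac{15}{16}+\frac16>1$. ∎

**Lemma 3.6.** *We have $\mathbb E\operatorname{len}(\hat y)=O(\operatorname{len}(y))$. Moreover, if $\delta=\bigl(1-y_t(B(p,R))\bigr)^+\le\frac1{48}$, then $\hat y_t(B(p,97\lambda^2R))\ge1$ with probability at least $1-2\delta$.*

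**Proof.** The length bound follows from Lemmas 3.3, 3.5 and 2.1.

The first application of Lemma 3.3 in Step I gives a point $c\in B(p,\lambda R)$ of mass more than $\frac{15}{16}$. By part (b) with radius $0$, the second application does not reduce this mass. So $c$ is a center. Using (b) for both applications gives $x_t(B(p,\lambda^2R))\ge1-\delta$, and hence $x_t(B(c,2\lambda^2R))\ge1-\delta$.

If $\gamma_t(c)\ge96\lambda^2R$, then $\bar x_t(c)\ge1-\delta$ by (4). Lemma 2.1 then gives $\hat y_t(c)\ge1$ with probability at least $1-2\delta$. Otherwise $B(p,97\lambda^2R)$ contains two hubs, and each of them has mass at least $\frac12$ in every outcome. ∎

### 3.5 Converting $\hat y$ to an integral schedule

**Step III: Consolidating again.** Apply Lemma 3.3 to $\hat y$ with $N=2$ and $\eta=\frac16$, and call the result $\hat x$. The points provided by part (a) have mass more than $\frac12$. Since $\hat x$ is half-integral, they have mass at least $1$.

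**Step IV: The integral flow.** Apply Lemma 2.1 to $\hat x$ with $N=1$ to obtain $S$.

**Theorem 3.7.** *For every rational schedule $y$, Steps I–IV compute in polynomial time a distribution of polynomial support over integral schedules that satisfies (1) and (2), with $\alpha=97\lambda^3$ and an absolute constant $\beta$.*

**Proof.** We run Steps III and IV on each of the polynomially many outcomes $\hat y$. Inequality (1) follows from Lemmas 3.6, 3.3 and 2.1.

Let $\delta=\bigl(1-y_t(B(p,R))\bigr)^+$. If $\delta>\frac1{48}$, then (2) is trivial. Otherwise $\hat y_t(B(p,97\lambda^2R))\ge1$ with probability at least $1-2\delta$. In that event, Step III gives a point $c\in B(p,\alpha R)$ with $\hat x_t(c)\ge1$, and Step IV keeps a facility at $c$. ∎

**Theorem 3.8.** *Multi-period $k$-median has a deterministic polynomial-time $O(1)$-approximation algorithm, and (P) has integrality gap $O(1)$.*

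**Proof.** Apply Theorem 3.7 to an optimal solution $(y,\xi)$ of (P). By (2),
$$\mathbb E\,d(j,S_t)\le48\alpha\int_0^\infty\bigl(1-y_t(B(j,R))\bigr)^+dR\le48\alpha\sum_id(i,j)\,\xi_{tij}.$$
Together with (1), this bounds the expected cost by $\max\{\beta,48\alpha\}$ times the LP value. Return the cheapest schedule in the support. ∎

## 4 Extensions

### 4.1 General connection costs

Suppose that serving client $j$ at distance $r$ in period $t$ costs $h_{tj}(r)$, where $h_{tj}$ is nonnegative, nondecreasing and efficiently computable. Let $\mathit{OPT}$ be the least value of movement plus connection cost.

**Theorem 4.1.** *We can compute in polynomial time an integral schedule $S$ with*
$$\operatorname{len}(S)+\sum_{t,j}h_{tj}\bigl(d(j,S_t)/\alpha\bigr)\le\beta\cdot\mathit{OPT}.$$

**Proof.** Solve (P) with connection costs $h_{tj}(d(i,j))$, and round by Theorem 3.7. Fix $t$, $j$ and $u\ge0$. The set $A_u=\{i\in V:h_{tj}(d(i,j))\le u\}$ is either empty or a ball $B(j,R)$ with $h_{tj}(R)\le u$. In both cases,
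$$\Pr\bigl[h_{tj}(d(j,S_t)/\alpha)>u\bigr]\le48\,(1-y_t(A_u))^+\le48\sum_{i\notin A_u}\xi_{tij}.$$
Integrate over $u$, sum over $t$ and $j$, add (1), and take the best schedule in the support. ∎

For $h_{tj}(r)=w_t(j)r^q$ with $q\ge1$, this is a $\beta\alpha^q$-approximation. In particular, it covers $k$-means connection costs.

### 4.2 Dynamic ordered $k$-median

In the problem of [9], each period $t$ has a set of clients, which we take to have size at most $n$, and weights $\omega_{t1}\ge\omega_{t2}\ge\dots\ge0$. Its connection cost is $o_t(v)=\sum_\ell\omega_{t\ell}v_\ell$, where $v_1\ge v_2\ge\cdots$ are the connection distances. We use the threshold technique of Chakrabarty and Swamy [4].

**Theorem 4.2.** *Dynamic ordered $k$-median has an $\alpha(\beta+4)$-approximation algorithm that makes $n^{O(T)}$ calls to Theorem 4.1. The ratio is independent of $T$, the weights, and the price of movement.*

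**Proof.** Fix $t$, and let $v^*$ be the sorted distance vector of an optimal solution. Write $\mathrm{Top}_\ell(v)$ for the sum of the $\ell$ largest entries of $v$. Put $\nu_\ell=\omega_{t\ell}-\omega_{t,\ell+1}\ge0$, where weights beyond the last are $0$. Then $o_t=\sum_\ell\nu_\ell\mathrm{Top}_\ell$.

Let $\ell'$ be the largest power of $2$ that is at most $\ell$. Let $\tau_\ell$ be the least number of the form $2^{-i}v^*_1$, with $0\le i\le\lceil\log_2n\rceil$, that is at least $v^*_{\ell'}$. Then $\tau_\ell\ge v^*_\ell$ and $\ell\tau_\ell\le4\,\mathrm{Top}_\ell(v^*)$. The vector $\tau$ is determined by $v_1^*$ and a monotone sequence of $O(\log n)$ integers of size $O(\log n)$. So there are $n^{O(1)}$ candidates per period, and we try all combinations.

Define $h_t(r)=\sum_\ell\nu_\ell(r-\tau_\ell)^+$. Since $\tau_\ell\ge v^*_\ell$, we have $\sum_jh_t(v_j^*)\le o_t(v^*)$. Since $\mathrm{Top}_\ell(v)\le\ell\tau_\ell+\sum_j(v_j-\tau_\ell)^+$ for every $v$, we also have
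$$o_t(v)=\alpha\,o_t(v/\alpha)\le\alpha\Bigl(4\,o_t(v^*)+\sum_jh_t(v_j/\alpha)\Bigr).$$
Apply Theorem 4.1 with the costs $h_t$, and sum over $t$. ∎

### 4.3 Facility-opening costs

Suppose that each facility located at $i$ in period $t$ also pays $f_t(i)\ge0$. Theorem 3.7 remains true, with a larger $\beta$, when $\operatorname{len}(y)$ is replaced by $\operatorname{len}(y)+\sum_{t,i}f_t(i)y_t(i)$.

To see this, use the new objective to choose the leaders and the pass in Lemma 3.3, and to choose $\bar x$ in Step II. Following a leader still costs at most twice the mass-weighted cost of the members from which it was chosen. Each time belongs to at most two passes, which loses at most another factor of $2$. Lemma 3.4 at most doubles the opening cost, since $x'\le2x$, and Lemma 2.1 preserves it in expectation.

## 5 Applications

Our results give an absolute constant ratio for each of the following problems in general metrics. The table lists the earlier guarantees known to us.

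| Problem | Earlier guarantee |
|---|---|
| Stochastic $k$-server | $O(\log n)$; constant on the line [8] |
| Dynamic ordered $k$-median, with a fixed number of periods greater than two | Depends on the weights and the price of movement [9] |
| Offline facility reallocation and $k$-page migration, with an arbitrary price of movement | $O(\log n)$ by the method of [8] |

**Stochastic $k$-server.** We are given initial server positions $S_0$ and explicit distributions $P_1,\dots,P_T$ on $V$. Requests $r_t\sim P_t$ are drawn independently and revealed one at a time, and a server must be moved to each request. The goal is an online policy with minimum expected movement. Let $\mathit{OPT}$ be the expected cost of the best online policy.

*Reduction to multi-period $k$-median.* The reduction is due to [8], and we include a short argument. Prescribe the start $S_0$, and take $F_t=V$, $w_0=0$ and $w_t=P_t$ for $t\ge1$.

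Let $A_t$ be the random configuration of the optimal policy after $t$ requests. The schedule with $S_t=A_{t-1}$ for $t\ge1$ has expected length at most $\mathit{OPT}$. Since $r_t$ is independent of $A_{t-1}$, its expected connection cost is $\sum_t\mathbb E\,d(r_t,A_{t-1})\le\mathit{OPT}$. So some schedule costs at most $2\,\mathit{OPT}$.

Conversely, a schedule $S$ defines a policy. At step $t$, move to $S_t$, then send the nearest server to $r_t$ and back. The expected cost of this policy is at most twice the cost of $S$. Theorem 3.8 now gives the following.

**Corollary 5.1.** *For stochastic $k$-server in any finite metric, we can compute in polynomial time an online policy whose expected cost is within an absolute constant factor of that of the best online policy.*

**Facility reallocation and $k$-page migration.** In facility reallocation [10, 12], a set of agents reports new positions in each period, and $k$ facilities may move before serving them. In $k$-page migration [2], one request per step is served from the nearest of $k$ pages, after which the pages may move. Let $D>0$ be the price per unit of movement.

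*Reduction to multi-period $k$-median.* Prescribe the start, take $F_t=V$, and give each agent or request demand $1/D$ in the period whose configuration serves it. This divides the objective by $D$. Theorem 3.8 therefore gives an $O(1)$-approximation for both offline problems, independent of $D$ and $k$.
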